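# Hyperbolicity is not necessary for solvability of the nonlinear Cauchy problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a semilinear first-order system in three space dimensions, with polynomial coefficients and a cubic nonlinearity, whose principal symbol has non-real eigenvalues at every point and in every direction. Nevertheless its Cauchy problem has a $C^\infty$ solution for every $C^\infty$ datum, on every time interval. In fact any two smooth states are joined by a smooth solution. In finite regularity, the solution can be chosen to depend holomorphically on the datum. Thus the Lax–Mizohata theorem, as a statement about existence, is false for nonlinear systems. The same system has a nonzero smooth solution with zero Cauchy data, so the Cauchy–Kovalevskaya solution need not be unique among smooth solutions.

## 1. Introduction

### 1.1. Known results

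Consider a first-order system
$$\partial_tu+\mathbf F(t,x,u,\partial_xu)=0,\qquad u|_{t=0}=h,\qquad x\in\mathbb R^d .$$
It is *hyperbolic* if its principal symbol $\sum_i\xi_i\,\partial\mathbf F/\partial(\partial_{x_i}u)$ has only real eigenvalues. For linear systems with smooth coefficients, hyperbolicity is necessary for solvability with general $C^\infty$ data. This is the Lax–Mizohata theorem [La, Mi]. For nonlinear systems with a non-real eigenvalue, the best results are of three kinds.

1. **Instability.** The problem is ill-posed if well-posedness includes a stability requirement. See Wakabayashi [W], Métivier [M2, §3], Lerner–Nguyen–Texier [LNT] and, in Gevrey classes, Morisse [Mo].

2. **Non-existence with limited loss of derivatives.** If $s>1+d/2$ and $s\le\sigma<2s-1-d/2$, some $H^\sigma$ data have no local $H^s$ solution. See Métivier [M2, §4] and Ndoumajoud–Texier [NT1].

3. **Non-existence with arbitrary loss, under structural assumptions.** This is known for scalar complex equations [HS, M2, LMX]. For systems, Métivier [M2, §4] and Ndoumajoud–Texier [NT2, Theorem 1] assume that the real eigenvalues are semisimple and of constant multiplicity. Then, for all $s>2+d/2$ and all $\sigma$, some $H^\sigma$ data have no local $H^s$ solution.

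These results leave the basic question open: *does solvability for all smooth data imply hyperbolicity?*

A related question concerns uniqueness. Métivier [M1] showed that Holmgren's theorem fails for analytic nonlinear systems; see also Hörmander [H2]. In that construction the Cauchy data are smooth but not analytic. To my knowledge, it was not known whether an analytic noncharacteristic problem with *analytic* data can have a smooth solution other than the Cauchy–Kovalevskaya solution.

We settle both questions with one example.

### 1.2. The system

Let $x=(x_0,x_1,x_2)\in\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ and $J=\{1,\dots,18\}$. The unknown is $u=(u_j)_{j\in J}\in\mathbb C^{18}$, and subscripts of $u$ are read modulo 18. For $j\in J$ put
$$L_j=\partial_t+K_j,\qquad K_j=-i\big(\partial_{x_0}+(t+j)\,\partial_{x_1}+(t+j)^2\,\partial_{x_2}\big),$$
$$F_j(u)=u_{j+1}u_{j+3}u_{j+5}+u_{j+1}u_{j+7}+u_{j+3}u_{j+11}.$$
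With $Lu=(L_ju_j)_j$ and $Ku=(K_ju_j)_j$, the system is
$$Lu=F(u).\tag{1}$$

Throughout, **we identify a frequency $\xi\in\mathbb R^3$ with the polynomial $\xi(\zeta)=\xi_0+\xi_1\zeta+\xi_2\zeta^2$.** Then $K_je^{i\xi\cdot x}=\xi(t+j)\,e^{i\xi\cdot x}$.

As a real $36\times36$ system, (1) has an antisymmetric principal symbol with eigenvalues $\pm i\,\xi(t+j)$, $j\in J$. For every $t$ and every $\xi\ne0$, at least 32 of them are non-real. So (1) is nowhere hyperbolic. All eigenvalues are semisimple, but the real eigenvalue $0$ does not have constant multiplicity.

### 1.3. New results

**Theorem 1.** *Let $T,\delta>0$ and $U,f\in C^\infty([0,T]\times\mathbb T^3;\mathbb C^{18})$. There is $u\in C^\infty([0,T]\times\mathbb T^3;\mathbb C^{18})$ such that*
$$Lu=F(u)+f,\qquad u(0)=U(0),\qquad u(T)=U(T),\qquad \sup_t\|u(t)-U(t)\|_{H^{-1}}<\delta .$$
*In particular, for every smooth datum and every $T$, system (1) has infinitely many smooth solutions on $[0,T]$.*

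**Theorem 2.** *Let $T,\rho>0$, let $s\geq1$ be an integer, and let $\sigma=4000s$. There is a bounded holomorphic map*
$$\mathcal S:\{h\in H^\sigma(\mathbb T^3;\mathbb C^{18}):\|h\|_{H^\sigma}<\rho\}\longrightarrow C^s([0,T]\times\mathbb T^3;\mathbb C^{18})$$
*such that $u=\mathcal S(h)$ solves (1) with $u(0)=h$.*

**Corollary 3.** *System (1) has a solution $u\in C^\infty(\mathbb R\times\mathbb R^3)$ that vanishes for $t\le0$ and for $t\geq1$, and whose support contains the origin. So the Cauchy–Kovalevskaya solution with zero data is not locally unique among smooth solutions.*

**Corollary 4.** *For every $T>0$ and every integer $s\geq1$ there is a matrix function $B\in C^s([0,T]\times\mathbb T^3)$ such that the linear non-hyperbolic problem $Lv=Bv$, $v(0)=h$, has a $C^s$ solution for every $h\in H^{4000s}$.*

Data on $\mathbb R^3$ can be cut off near a point and made periodic. Hence Theorem 2 shows that [NT2, Theorem 1] becomes false if constant multiplicity is dropped, even when semisimplicity is kept. It also shows that the general non-existence theorem in item 2 has the right form: an upper bound on $\sigma$, linear in $s$, is unavoidable. Theorem 1 rules out any general theorem of non-existence of classical solutions for $C^\infty$ or Gevrey data.

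There is no conflict with item 1. Those results assume uniqueness, or concern stability around a $C^\infty$ reference solution.

The numbers 18 and 4000 are not optimized. We make no claim about dimensions one and two, or about Gevrey regularity of the solutions.

### 1.4. The idea

On the frequency $\xi$, the operator $L_j$ is $\partial_t+\xi(t+j)$. If $\xi(t+j)$ crosses zero upwards, $L_j$ has a Gaussian null solution localized in time. We call this a *wave*. If it crosses downwards, a source must satisfy one moment condition to have a localized solution. We call this an *obstruction*. This is the mechanism behind Hörmander's non-solvability theorem [H1].

We cancel each obstruction by a product of waves of higher frequency. These waves create new obstructions, which are cancelled in turn. Section 2 arranges the frequencies so that only the intended products reach an obstruction directly. Every other interaction passes through a time integration and gains a small factor. Section 3 uses this gain in a contraction argument. The outcome is a correction that reduces the error by an *arbitrary* power of the frequency, while raising the frequency to a *fixed* power. Section 4 iterates this correction.

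Cancelling an error by products of fast oscillations goes back to Nash [N], and doing so to high order goes back to Källén [K]. Frequency cascades appear in linear non-uniqueness examples such as that of Pliś [P]. Inserting auxiliary waves to make a linearized problem surjective is in the spirit of Coron's return method [C]. The proofs below use no result from these works.

## 2. A hierarchy of frequencies

A *monomial of $F_j$* is one of the subsets $\{j+1,j+3,j+5\}$, $\{j+1,j+7\}$, $\{j+3,j+11\}$ of $J$, with elements reduced modulo 18. We use three properties.

* **(F1)** The elements of a monomial of $F_j$ have parity opposite to that of $j$.
* **(F2)** The two quadratic monomials of $F_j$ are disjoint.
* **(F3)** If a monomial of $F_j$ is contained in a monomial of $F_i$, then they are equal and $i=j$.

For (F3), note that the differences within a monomial are $\pm2,\pm4$ for the first kind, $\pm6$ for the second, and $\pm8$ for the third. These eight residues modulo 18 are distinct.

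Let $\mathcal P$ be the space of rational polynomials of degree at most 2.

* An **obstruction** is a pair $o=(j,\alpha)\in J\times\mathcal P$ with $\alpha(j)=0$ and $\alpha'(j)\le0$. In particular, every $(j,0)$ is an obstruction.
* A **wave of type $a\in J$** is a $\beta\in\mathcal P$ with $\beta(a)=0$, $\beta'(a)>0$, and $\beta(i)\neq0$ for all $i\in J\setminus\{a\}$.

A wave determines its type. If $\beta$ is a wave, then no pair $(j,\beta)$ is an obstruction, and $-\beta$ is not a wave.

Suppose we are given a set $S$ of waves, each with a positive integer called its *generation*. A *representation* of $\alpha\in\mathcal P$ is an expression of $\alpha$ as a nonempty finite sum of elements of $S$, with repetitions allowed. Its *cost* is the sum of the generations of its terms. Let $\Gamma$ be the set of polynomials that have a representation.

**Lemma 5.** *There is such a set $S$, with finitely many waves in each generation and with $0\in\Gamma$, which is partitioned into "teams" $S_o$, indexed by the obstructions $o=(j,\alpha)$ with $\alpha\in\Gamma$, so that the following hold.*

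**(a)** *The team $S_o$ has three members if $\alpha=0$ and two otherwise. Their sum is $\alpha$. Their types are distinct and form a monomial of $F_j$. They have a common generation $g_o$, and $g_o=1$ if $\alpha=0$.*

**(b)** *Let $S'\subset S$ be a nonempty set of waves with distinct types, all lying in one monomial of $F_i$. If the sum $\gamma$ of $S'$ satisfies $\gamma(i)=0$, then $(i,\gamma)$ is an obstruction and $S'=S_{(i,\gamma)}$.*

**(c)** *For $o=(j,\alpha)$, every representation of $\alpha$ has at least $|S_o|$ terms and cost at least $|S_o|\,g_o-3$.*

*Proof.* Let $g\geq0$, and suppose the finitely many waves of generation at most $g$ have been chosen. Define:

* $\Sigma_g$, the set of sums of at most $2g$ such waves, with repetitions, including the empty sum $0$;
* $Y_g=\{\pm\gamma(i):\gamma\in\Sigma_g,\ i\in J\}$;
* $Q_g$, the set of $\alpha\in\mathcal P$ that take a value in $Y_g$ at three or more points of $J$.

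These sets are finite, the last by Lagrange interpolation. They increase with $g$, and $\Sigma_g\subset Q_g$. Also $Q_0=\{0\}$. Put $Q_{-1}=\emptyset$.

Generation $g+1$ will consist of one team for each obstruction $(j,\alpha)$ with $\alpha\in Q_g\setminus Q_{g-1}$. We add these teams one at a time. Each has the form
$$\beta_a=\beta_a^0+n\,e_a\quad(a\in M),\qquad \sum_{a\in M}\beta_a^0=\alpha,\qquad\sum_{a\in M}e_a=0 .$$
Here $M$ is a monomial of $F_j$, $n$ is a large integer, and
$$e_a(i)\ne0\quad\text{for all }a\in M,\ i\in J\setminus M.\tag{2}$$
For $a\ne b$ in $J$ let $p_{ab}(\zeta)=(a-b)(\zeta-a)(\zeta-b)$. Then $p_{ba}=-p_{ab}$ and $p_{ab}'(a)>0$.

*Case $g=0$.* Here $\alpha=0$. Let $M$ be the cubic monomial of $F_j$, and put
$$\beta_a^0=0,\qquad e_a=\sum_{b\in M\setminus\{a\}}\nu_{ab}\,p_{ab},$$
with positive rationals $\nu_{ab}=\nu_{ba}$. For $i\ne a$, the number $e_a(i)$ is a nonzero linear form in $\nu$. Choose $\nu$ outside the corresponding finitely many hyperplanes. Then each $\beta_a$ is a wave of type $a$, and (2) holds.

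*Case $g\geq1$.* We have $\alpha\notin Q_{g-1}$ and $\alpha(j)=0\in Y_{g-1}$. So $\alpha(i)\in Y_{g-1}$ for at most one $i\ne j$. By (F1) and (F2), one of the quadratic monomials $M=\{a,b\}$ of $F_j$ has $\alpha(a),\alpha(b)\notin Y_{g-1}$. Choose $\beta^0_a\in\mathcal P$ with $\beta_a^0(a)=0$ and $\beta_a^0(b)=\alpha(b)$. Put
$$\beta_b^0=\alpha-\beta_a^0,\qquad e_a=p_{ab},\qquad e_b=p_{ba}.$$
Then $\beta_a(a)=0$ and $\beta_a(b)=\alpha(b)$. As $n\to\infty$, we have $\beta_a'(a)\to+\infty$ and $|\beta_a(i)|\to\infty$ for $i\notin M$. So for large $n$,
$$\beta_a(i)\notin Y_{g-1}\ \ (i\ne a),\qquad \beta_a'(a)+\gamma'(a)>0\ \ (\gamma\in\Sigma_{g-1}).$$
The same holds with $a$ and $b$ exchanged. Hence $\beta_a,\beta_b$ are waves of types $a,b$, and we obtain the following separation property:
$$\text{if $\beta$ has generation $g+1\geq2$ and $\gamma\in\Sigma_{g-1}$, then no $(i,\beta+\gamma)$ is an obstruction.}\tag{3}$$

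In both cases we take $n$ so large that the new waves differ from all earlier ones.

*Property (b) is preserved for large $n$.* Let $i$ and $S'$ be as in (b), and suppose that $S'$ meets the new team. If $S'$ contains the whole team, (F3) shows that $i=j$ and that $S'$ is this team.

Otherwise, since the team has at most three members, the coefficient of $n$ in the sum $\gamma$ of $S'$ is $\pm e_a$ for some $a\in M$. The set $M$ meets a monomial of $F_i$, so $i\notin M$ by (F1). By (2), $\gamma(i)\neq0$ for large $n$. There are only finitely many choices of $i$ and $S'$ to consider.

This completes the construction, and gives (a) and (b). A sum of cost $g$ lies in $\Sigma_g\subset Q_g$, so every obstruction $(j,\alpha)$ with $\alpha\in\Gamma$ receives a team.

*Proof of (c).* Neither one wave nor two waves can sum to $0$. This proves (c) for $\alpha=0$.

Now let $\alpha\in Q_g\setminus Q_{g-1}$ with $g\geq1$, so that $g_o=g+1$. Since $\alpha$ is not a wave, every representation has at least two terms. Suppose one has cost at most $2g-2$. Then $g\geq2$ and there are at most $2g-2$ terms. Since $\alpha\notin\Sigma_{g-1}$, some term has generation $g'\geq g$. The other terms have total cost at most $g-2\le g'-2$, so their sum lies in $\Sigma_{g'-2}$. This contradicts (3). Hence the cost is at least $2g-1=2g_o-3$. ∎

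## 3. The correction step

Let $\mathcal W^m$ be the space of $\mathbb C^{18}$-valued distributions on $\mathbb T^3$ with finite norm $\sum_{j,k}(1+|k|)^m|\hat u_j(k)|$. For $m\geq0$ it is a Banach algebra under componentwise multiplication. Write $\|\cdot\|_m$ for the norm of $L^\infty([0,T];\mathcal W^m)$, and put
$$X=L^\infty([0,T];\mathcal W^0),\qquad\|\cdot\|=\|\cdot\|_0 .$$
We write $\deg u\le\lambda$ if $\hat u(t,k)=0$ for $|k|>\lambda$.

**Proposition 6.** *For every $T>0$ and every integer $r\geq1$ there is $\lambda_*(r,T)$ with the following property. Let $\lambda\geq\lambda_*$ be an integer and let $0<\varepsilon\le1$. Suppose $u,R\in X$ satisfy*
$$\deg u\le\lambda,\qquad\deg R\le3\lambda,\qquad\|u\|<\lambda,\qquad\|R\|<\varepsilon^3\lambda^4.\tag{4}$$
*Then there are $v,E\in X$, with $v$ Lipschitz in $t$ and $v(0)=v(T)=0$, such that*
$$Lv=F(u+v)-F(u)+R-E,\tag{5}$$
$$\deg v\le\lambda^{33},\qquad\|v\|\le\varepsilon\lambda^3,\qquad\|v\|_{-1}\le\lambda^{-1},\qquad\|E\|\le\lambda^{-r}.\tag{6}$$
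*For fixed $r,T,\lambda,\varepsilon$, the map $(u,R)\mapsto(v,E)\in X\times X$ is holomorphic on the product of open balls defined by (4).*

In the proof, $C$ denotes constants depending only on $r$ and $T$. We take $\lambda$ large in terms of $r$ and $T$ only.

### Step 1. Finitely many harmonics, and a weight

Let $\Lambda\subset\Gamma$ be the set of polynomials having a representation of cost at most $r+10$. It is finite and contains $0$. Let $\mathcal O$ be the set of obstructions $(j,\alpha)$ with $\alpha\in\Lambda$. For $o\in\mathcal O$, Lemma 5(c) gives $2g_o\le r+13$, so $S_o\subset\Lambda$.

The conclusions of Lemma 5 are unchanged if all waves are multiplied by one positive integer. So we may assume that the elements of $\Lambda$ have integer coefficients.

For $\alpha\in\Gamma$ define
$$w(\alpha)=\sup\{\varepsilon^n\lambda^{-c}:\ \alpha\text{ has a representation with $n$ terms and cost }c\}.$$
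Then
$$0<w\le\varepsilon/\lambda,\qquad w(\alpha)w(\beta)\le w(\alpha+\beta),\qquad w\le\lambda^{-r-10}\ \text{ on }\Gamma\setminus\Lambda.\tag{7}$$
For $o=(j,\alpha)\in\mathcal O$ define the amplitude $\kappa_o=\varepsilon\lambda^{3-g_o}$. Lemma 5(a) and (c) give
$$\kappa_o\le\lambda^3w(\beta)\ \ (\beta\in S_o),\qquad w(\alpha)\le\lambda^3(\varepsilon\lambda^{-g_o})^{|S_o|}\le\lambda^{-3}\kappa_o^{|S_o|}.\tag{8}$$
For $\alpha=0$ we also have
$$w(0)\geq\varepsilon^3\lambda^{-3},\qquad\kappa_o^{|S_o|}=\varepsilon^3\lambda^6.\tag{9}$$

### Step 2. Short time intervals and profiles

Put $\mu=\lambda^{-16}$. Divide $[0,T]$ into equal intervals of length between $4\mu\lambda$ and $5\mu\lambda$. It suffices to construct $v$ on each interval, vanishing at both endpoints.

Fix one interval, and choose $t_0\in\mu\mathbb Z$ within $\mu$ of its midpoint. The variable $\tau=(t-t_0)/\mu$ ranges over $I=[\tau_-,\tau_+]$, where $\lambda+1\le\pm\tau_\pm\le3\lambda$.

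For an integer polynomial $\alpha\in\mathcal P$ put
$$\xi_\alpha(\zeta)=\mu^{-2}\alpha(\zeta-t_0).$$
Since $\mu^{-1}$ and $\mu^{-1}t_0$ are integers, $\xi_\alpha\in\mathbb Z^3$. The map $\alpha\mapsto\xi_\alpha$ is additive. Translation preserves the leading coefficient of a polynomial, so
$$\lambda^{32}\le|\xi_\alpha|\le C\lambda^{32}\qquad(\alpha\in\Lambda\setminus\{0\}).\tag{10}$$
For any function $y(\tau,x)$,
$$L_j\big(y\,e^{i\xi_\alpha\cdot x}\big)=\Big[\mu^{-1}\big(\partial_\tau+\Phi_{j,\alpha}'(\tau)\big)y+K_jy\Big]e^{i\xi_\alpha\cdot x},\tag{11}$$
where
$$\Phi_{j,\alpha}(\tau)=\mu^{-1}\int_0^\tau\alpha(j+\mu\eta)\,d\eta=\mu^{-1}\alpha(j)\,\tau+\tfrac12\alpha'(j)\,\tau^2+\tfrac16\mu\,\alpha''\,\tau^3 .$$
For $\alpha\in\Lambda$ and large $\lambda$, the following hold on $I$:
$$\begin{aligned}&\alpha(j)\ne0:&&\operatorname{sign}(\alpha(j))\,\Phi_{j,\alpha}'\geq2;\\&\alpha(j)=0:&&|\Phi_{j,\alpha}(\tau)-\tfrac12\alpha'(j)\tau^2|\le1.\end{aligned}\tag{12}$$

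Let $\mathcal A$ be the Banach algebra of scalar functions on $\mathbb T^3$ with norm
$$|y|_{\mathcal A}=\sum_ke^{|k|/\lambda}|\hat y(k)|.$$
Let $\Pi$ be the Fourier projection onto $|k|\le\lambda^2$. The operator $K_j$ has norm at most $C\lambda^2$ on $\Pi\mathcal A$.

A *profile* is a finitely supported family $V=(V_{j,\alpha})$ of elements of $L^\infty(I;\mathcal A)$, indexed by $j\in J$ and by the integer polynomials $\alpha\in\Gamma$. Its *realization* $\langle V\rangle$ and its norm are
$$\langle V\rangle_j=\sum_\alpha V_{j,\alpha}\,e^{i\xi_\alpha\cdot x},\qquad\|V\|_*=\sum_{j,\alpha}\operatorname*{ess\,sup}_{\tau\in I}\frac{|V_{j,\alpha}(\tau)|_{\mathcal A}}{w(\alpha)\chi_\alpha(\tau)}.$$
Here $\chi_0=1$, and $\chi_\alpha(\tau)=e^{-|\tau|}$ for $\alpha\neq0$. By (7), $\|\langle V\rangle\|\le(\varepsilon/\lambda)\|V\|_*$ on our interval.

Scalar components of profiles are multiplied by convolution in $\alpha$, and realization respects this product. The norm $\|\cdot\|_*$ is submultiplicative, by (7) and the inequality $\chi_\alpha\chi_\beta\le\chi_{\alpha+\beta}$. The operators $K$ and $\Pi$ act on each coefficient $V_{j,\alpha}$.

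We regard $u$ and $R$ as profiles supported at $\alpha=0$. By (4), multiplication by a component of $u$ has operator norm at most $e\lambda$. By (4) and (9),
$$|R_j(\tau)|_{\mathcal A}\le e^3\varepsilon^3\lambda^4,\qquad\|R\|_*\le C\lambda^7.\tag{13}$$

Let $\mathcal V$ be the Banach space of profiles supported in $\Lambda$ with values in $\Pi\mathcal A$. For $V\in\mathcal V$ define the profile
$$N(V)=F(u+V)-F(u)-KV+R .$$
Every term of $F(u+V)-F(u)$ has at most three factors, at least one of which is a component of $V$. Therefore, when $\|V\|_*\le C\lambda^3$,
$$\|N(V)\|_*\le C\lambda^9,\qquad\|DN(V)\|\le C\lambda^6,\qquad\|D^2N(V)\|\le C\lambda^3,\tag{14}$$
where the operator norms refer to $\|\cdot\|_*$.

We shall find $V\in\mathcal V$, Lipschitz in $\tau$, such that
$$(\partial_\tau+\Phi_{j,\alpha}')V_{j,\alpha}=\mu\,\Pi N(V)_{j,\alpha}\qquad(j\in J,\ \alpha\in\Lambda).\tag{15}$$

### Step 3. The linear problem

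Fix $(j,\alpha)\in J\times\Lambda$ and write $\Phi=\Phi_{j,\alpha}$. For $\phi\in L^\infty(I;\mathcal A)$ put
$$(G_{j,\alpha}\phi)(\tau)=\int_{b}^\tau e^{\Phi(\eta)-\Phi(\tau)}\phi(\eta)\,d\eta,$$
with the following base point.

| Case | Base point $b$ |
|---|---|
| $\alpha(j)>0$ | $\tau_-$ |
| $\alpha(j)<0$ | $\tau_+$ |
| $\alpha(j)=0$ and $\alpha'(j)>0$ | $0$ |
| $(j,\alpha)\in\mathcal O$ | $\tau_-$ if $\tau<0$, and $\tau_+$ if $\tau>0$ |

In the first three cases, $G_{j,\alpha}\phi$ is a Lipschitz solution of $(\partial_\tau+\Phi')y=\phi$ on $I$.

In the last case, write $o=(j,\alpha)$. The function $G_{j,\alpha}\phi$ vanishes at $\tau_\pm$ and solves the equation on each side of $0$. Its left and right limits at $0$ differ by
$$\ell_o(\phi)=\int_Ie^{\Phi(\eta)}\phi(\eta)\,d\eta .$$
So it is a Lipschitz solution on $I$ whenever $\ell_o(\phi)=0$.

We claim that
$$|\phi|_{\mathcal A}\le\chi_\alpha\quad\Longrightarrow\quad|G_{j,\alpha}\phi|_{\mathcal A}\le C\lambda\chi_\alpha,\quad\text{and in the last case}\quad|\ell_o(\phi)|_{\mathcal A}\le C\lambda.\tag{16}$$

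In the first two cases, (12) bounds the kernel by $e^{-2|\tau-\eta|}$. In the third case, $\alpha'(j)\geq1$ and $\eta$ lies between $0$ and $\tau$. The kernel is then at most $e^{2-(\tau^2-\eta^2)/2}\le e^{2-(\tau-\eta)^2/2}$. In these three cases (16) follows from $e^{-|\eta|}\le e^{|\tau-\eta|}e^{-|\tau|}$.

In the last case, $|\eta|\geq|\tau|$ and $\alpha'(j)\le0$. So the kernel is at most $e^2$ and $\chi_\alpha(\eta)\le\chi_\alpha(\tau)$. Also $e^\Phi\le e$. Since $|I|\le6\lambda$, (16) follows.

Together, the operators $G_{j,\alpha}$ define an operator $G$ from profiles to profiles supported in $\Lambda$; coefficients outside $\Lambda$ are discarded. Its norm is at most $C\lambda$.

### Step 4. The waves

Distinguish one member of each team $S_o$, $o\in\mathcal O$. Let $z=(z_o)_{o\in\mathcal O}\in(\Pi\mathcal A)^{\mathcal O}$, with norm $|z|=\max_o|z_o|_{\mathcal A}$.

Define a profile $W(z)\in\mathcal V$ as follows. For $o\in\mathcal O$ and $\beta\in S_o$ of type $a$, write $\Phi_\beta=\Phi_{a,\beta}$ and put
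$$W(z)_{a,\beta}=\kappa_o\,e^{-\Phi_\beta(\tau)}\cdot\begin{cases}z_o&\text{if $\beta$ is distinguished,}\\1&\text{otherwise.}\end{cases}$$
All other coefficients are zero. This is well defined because the teams are disjoint.

Each coefficient satisfies $(\partial_\tau+\Phi'_{j,\alpha})W_{j,\alpha}=0$. The map $W$ is affine. By (8) and the bound $e^{-\Phi_\beta}\le e^{1-\tau^2/2}$,
$$\|W(z)\|_*\le C\lambda^3\quad(|z|\le1),\qquad\|DW\|\le C\lambda^3.\tag{17}$$

The key identity is the following. For every $o=(j,\alpha)\in\mathcal O$,
$$N(W(z))_{j,\alpha}=\kappa_o^{|S_o|}\,z_o\,\exp\Big(-\sum_{\beta\in S_o}\Phi_\beta\Big)+\mathbf 1_{\alpha=0}\,R_j.\tag{18}$$

To prove it, note first that $(KW)_{j,\alpha}=0$, because $\alpha$ is not a wave. Next expand $F_j(u+W)-F_j(u)$. Each contribution to the coefficient of index $\alpha$ comes from a nonempty set of waves with sum $\alpha$, whose types are distinct and lie in one monomial of $F_j$. Since $\alpha(j)=0$, Lemma 5(b) says that this set is $S_o$. Its types fill a monomial of $F_j$, and by (F3) they lie in no other. So it contributes exactly once, with no factor of $u$. This proves (18).

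Put
$$c_o=\int_I\exp\Big(\Phi_{j,\alpha}-\sum_{\beta\in S_o}\Phi_\beta\Big)d\tau .$$
The integrand is positive, and by (12) its exponent is bounded by $C$ in absolute value on $[-1,1]$. Hence $c_o\geq1/C$.

### Step 5. A contraction

Give $(\Pi\mathcal A)^{\mathcal O}\times\mathcal V$ the norm $\max(|z|,\lambda^5\|y\|_*)$. On its closed unit ball put
$$\Delta(z,y)=N(W(z)+y)-N(W(z)).$$
Define a map $(z,y)\mapsto(\tilde z,\tilde y)$ by
$$\tilde y=\mu\,G\,\Pi N(W(z)+y),\qquad\tilde z_o=-\frac{\ell_o\big(\mathbf 1_{\alpha=0}R_j+\Pi\Delta(z,y)_{j,\alpha}\big)}{c_o\,\kappa_o^{|S_o|}}\quad\big(o=(j,\alpha)\in\mathcal O\big).$$
Here $\Pi R=R$, since $3\lambda\le\lambda^2$. We show that this map and its derivative are bounded by $C/\lambda$ on the ball.

*The component $\tilde y$.* By (14) and (17), $N(W(z)+y)$ and its derivative in $(z,y)$ are bounded by $C\lambda^9$. Hence $\lambda^5\tilde y$ and its derivative are bounded by
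$$C\lambda^5\cdot\lambda^{-16}\cdot\lambda\cdot\lambda^9=C/\lambda .$$

*The contribution of $R$ to $\tilde z_o$.* It does not depend on $(z,y)$. By (9), (13) and (16), it is bounded by
$$C\lambda\cdot\varepsilon^3\lambda^4/(\varepsilon^3\lambda^6)=C/\lambda .$$

*The contribution of $\Delta$ to $\tilde z_o$.* By (14), $\Delta$ and its derivative in $y$ are bounded by $C\lambda^6\lambda^{-5}=C\lambda$. Its derivative in $z$ is $\big(DN(W+y)-DN(W)\big)DW$, which is bounded by $C\lambda^3\lambda^{-5}\lambda^3=C\lambda$. By (16) and (8), this contribution and its derivative are bounded by
$$C\lambda\cdot\lambda\,w(\alpha)/\kappa_o^{|S_o|}\le C/\lambda .$$

So for large $\lambda$ the map is a contraction of the ball, with constant at most $1/2$. Let $(z,y)$ be its fixed point and put $V=W(z)+y$.

By (18), the equation $\tilde z_o=z_o$ says exactly that $\ell_o\big(\Pi N(V)_{j,\alpha}\big)=0$. Thus all the jumps in Step 3 vanish. Therefore $V$ is Lipschitz and solves (15). Moreover $\|V\|_*\le C\lambda^3$. Since $W_{j,0}=0$ and $(j,0)\in\mathcal O$, we also have
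$$V_{j,0}=y_{j,0},\qquad V_{j,0}(\tau_\pm)=0.\tag{19}$$

### Step 6. Truncation errors and the cutoff

Let $N^\flat$ be the restriction of $\Pi N(V)$ to $\Lambda$. By (11) and (15),
$$L\langle V\rangle=\langle N^\flat+KV\rangle=F(u+\langle V\rangle)-F(u)+R-\langle N(V)-N^\flat\rangle .$$
In the last term, the harmonics outside $\Lambda$ have weight at most $\lambda^{-r-10}$. The frequencies $|k|>\lambda^2$ gain a factor $e^{-\lambda}$ from the norm of $\mathcal A$. By (14),
$$\|\langle N(V)-N^\flat\rangle\|\le C\lambda^9(\lambda^{-r-10}+e^{-\lambda}).\tag{20}$$

Write $\langle\cdot\rangle_{\rm osc}$ for the realization with the term $\alpha=0$ omitted. Put
$$\theta(\tau)=\min(1,\tau-\tau_-,\tau_+-\tau),\qquad\omega=(1-\theta)\langle V\rangle_{\rm osc},\qquad v=\langle V\rangle-\omega .$$
By (19), $v$ vanishes at $\tau_\pm$. Equation (5) holds with
$$E=\langle N(V)-N^\flat\rangle+F(u+v)-F(u+v+\omega)+L\omega,\tag{21}$$
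where
$$L\omega=-\mu^{-1}\theta'\,\langle V\rangle_{\rm osc}+(1-\theta)\langle N^\flat+KV\rangle_{\rm osc}.\tag{22}$$

We have $\|v\|\le(\varepsilon/\lambda)\|V\|_*\le C\varepsilon\lambda^2\le\varepsilon\lambda^3$. On the support of $1-\theta$ we have $|\tau|\geq\lambda$, so $\chi_\alpha\le e^{-\lambda}$ there for $\alpha\ne0$. It follows that $\|\omega\|\le C\lambda^2e^{-\lambda}$ and $\|L\omega\|\le C\lambda^{18}e^{-\lambda}$. Together with (20), this gives
$$\|E\|\le C\lambda^{-r-1}+C\lambda^{18}e^{-\lambda}\le\lambda^{-r}.$$

By (10), $\deg v\le C\lambda^{32}+\lambda^2\le\lambda^{33}$. The part of $v$ with $\alpha\ne0$ has frequencies of size at least $\lambda^{32}/2$. By (19), the part with $\alpha=0$ has norm at most $\lambda^{-5}$. Hence $\|v\|_{-1}\le C\lambda^{-30}+\lambda^{-5}\le\lambda^{-1}$. This proves (6).

Finally, the map of Step 5 is a continuous complex polynomial in $(z,y,u,R)$, and none of our choices depended on $(u,R)$. Its iterates starting from $0$ are polynomials in $(u,R)$, and they converge uniformly on the set (4). So the fixed point is holomorphic in $(u,R)$. By (21) and (22), $v$ and $E$ are continuous polynomials in $(z,y,u,R)$, so they are holomorphic too. ∎

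## 4. Proofs of the main results

### 4.1. The iteration

Given $U$ and $f$, put $\rho_m=\|U\|_m+\|f-LU\|_m$. Let $\lambda_0$ be a large integer and $\lambda_{q+1}=\lambda_q^{33}$. Let $P_q$ be the Fourier projection onto $|k|\le\lambda_q$; it commutes with $L$. Define
$$u_q=P_qU+\sum_{i<q}v_i,\qquad R_q=P_qf+F(u_q)-Lu_q .$$
Here $(v_q,E_q)$ is given by Proposition 6 applied to $(u_q,R_q)$, with parameters $\lambda_q,r_q,\varepsilon_q$. We specify $r_q$ and $\varepsilon_q$ below, and we must check (4) at every step.

The bounds $\deg u_q\le\lambda_q$ and $\deg R_q\le3\lambda_q$ follow from (6).

For $q=0$ take $\varepsilon_0=1$. We have $\|u_0\|\le\rho_0$ and $\|R_0\|\le C(1+\rho_0)^3$, so (4) holds if $\lambda_0$ is large.

Suppose step $q$ has been carried out. Then $u_{q+1}=u_q+v_q+(P_{q+1}-P_q)U$, so
$$\|u_{q+1}\|\le\lambda_q+\lambda_q^3+\rho_0\le2\lambda_q^3<\lambda_{q+1}.$$
By (5),
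$$R_{q+1}=E_q+(P_{q+1}-P_q)(f-LU)+F(u_{q+1})-F(u_q+v_q).$$
Hence, with an absolute constant $C$, for every $m\geq0$,
$$\|R_{q+1}\|\le\lambda_q^{-r_q}+C\rho_m\lambda_q^{6-m}.\tag{23}$$
In particular,
$$\|R_{q+1}\|\le\lambda_q^{7-m}\qquad\text{if }r_q\geq m\text{ and }\lambda_0\geq1+C\rho_m.\tag{24}$$
Also, by (6),
$$\|v_q\|_s\le2^s\varepsilon_q\lambda_q^{33s+3}.\tag{25}$$

Suppose that the iteration continues for all $q$, that $\|R_q\|\to0$, and that $\sum_q\|v_q\|_s<\infty$ for some integer $s\geq1$. In both applications below $P_qU\to U$ in $C([0,T];\mathcal W^s)$, so $u_q$ converges in that space to
$$u=U+\sum_qv_q .$$
Passing to the limit in
$$u_q(t)-u_q(0)=\int_0^t\big(P_qf+F(u_q)-Ku_q-R_q\big)\,dt'$$
gives $Lu=F(u)+f$. As $f$ is smooth, differentiating the equation gives $\partial_t^ku\in C([0,T];\mathcal W^{s-k})$ for $k\le s$. So $u\in C^s([0,T]\times\mathbb T^3)$.

Moreover $u(0)=U(0)$, $u(T)=U(T)$, and
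$$\|u-U\|_{-1}\le\sum_q\lambda_q^{-1}\le2/\lambda_0.\tag{26}$$

### 4.2. Proof of Theorem 1

Here every $\rho_m$ is finite. Take $\lambda_0$ large, with $\lambda_0\geq\lambda_*(7,T)$ and $\lambda_0\geq1+C\rho_7$. Let $r_q$ be the largest integer $r\le q+7$ with $\lambda_*(r,T)\le\lambda_q$. Then $r_q\geq7$ and $r_q\to\infty$.

By (24) with $m=7$, each completed step gives $\|R_{q+1}\|\le1$. For $q\geq1$ we may therefore define $\varepsilon_q\in(0,1]$ by
$$\varepsilon_q^3=\max(\|R_q\|,\lambda_q^{-q}).$$
Then (4) holds, and the iteration continues for all $q$.

Since (23) holds for every $m$ and $r_q\to\infty$, we have $\|R_q\|=O(\lambda_q^{-n})$ for every $n$. The same is then true of $\varepsilon_q$. By (25), $\sum_q\|v_q\|_s<\infty$ for every $s$. So $u$ is a smooth solution with the prescribed values at $0$ and $T$.

The $\mathcal W^{-1}$ norm controls the $H^{-1}$ norm, so (26) gives the approximation statement when $\lambda_0$ is large. Taking $f=0$ and varying $U(T)$ gives infinitely many solutions of (1) with a given datum. ∎

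### 4.3. Proof of Theorem 2

Take $U(t)=h$, $f=0$ and $m=3600s$. By Cauchy–Schwarz, $\rho_m\le C_{T,s}\|h\|_{H^{m+3}}$, which is bounded on the given ball of $H^\sigma$. So we can fix a large $\lambda_0\geq\lambda_*(m,T)$ independently of $h$. Put
$$r_q=m\quad(q\geq0),\qquad\varepsilon_q=\lambda_q^{-33s-4}\quad(q\geq1).$$
Since $3600s-7>33(99s+8)$ for $s\geq1$, (24) gives
$$\|R_{q+1}\|\le\lambda_q^{7-m}<\lambda_{q+1}^{-99s-8}=\varepsilon_{q+1}^3\lambda_{q+1}^4 .$$
So the iteration continues for all $q$, and $\|R_q\|\to0$. By (25), $\|v_q\|_s\le2^s/\lambda_q$ for $q\geq1$. We define $\mathcal S(h)=u$.

All parameters are independent of $h$. By induction and Proposition 6, the functions $u_q,R_q,v_q,E_q$ depend holomorphically on $h$. The series $\sum_q v_q$ is bounded and converges uniformly on the ball, with values in $C([0,T];\mathcal W^s)$. So $\mathcal S$ is bounded and holomorphic into that space.

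By the equation, each $\partial_t^ku\in C([0,T];\mathcal W^{s-k})$ with $k\le s$ is a continuous polynomial function of $u$. Hence $\mathcal S$ is bounded and holomorphic into $C^s([0,T]\times\mathbb T^3)$. ∎

### 4.4. Proof of Corollary 3

Apply Theorem 1 with $T=1$, $f=0$, a nonzero $U$ with $U(0)=U(1)=0$, and $\delta$ small. We get a nonzero smooth solution $u$ of (1) with $u(0)=u(1)=0$. Since $F(0)=0$, the equation forces all derivatives of $u$ to vanish at $t=0$ and $t=1$. Its extension by zero is therefore a smooth solution on $\mathbb R\times\mathbb T^3$, with nonempty compact support.

Choose a point $(t_*,x_*)$ of the support with $t_*$ minimal, and lift $u$ to $\mathbb R\times\mathbb R^3$. The invertible linear map
$$Ax=(x_0,\ x_1+t_*x_0,\ x_2+2t_*x_1+t_*^2x_0)$$
sends $(1,\zeta,\zeta^2)$ to $(1,\zeta+t_*,(\zeta+t_*)^2)$. Hence $u(t+t_*,x_*+Ax)$ also solves (1). It vanishes for $t\le0$ and for $t\geq1$, and its support contains the origin. ∎

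### 4.5. Proof of Corollary 4

Differentiate the identities $L\mathcal S(h)=F(\mathcal S(h))$ and $\mathcal S(h)|_{t=0}=h$ at $h=0$. Then $v=D\mathcal S(0)h$ solves $Lv=Bv$ and $v(0)=h$, with $B=F'(\mathcal S(0))\in C^s$. ∎
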